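# Localization at every disorder strength in the two-dimensional Lieb lattice and its extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all eigenstates of the disordered two-dimensional Lieb lattice and of its extensions $\mathcal L(n)$ are exponentially localized, for every $n\ge1$ and every disorder strength $W>0$. Earlier transfer-matrix studies had indicated this for $n\le4$ and $W\ge1$. The result covers flat and dispersive bands, and holds for the box distribution and for a class of non-uniform distributions. We also prove dynamical localization away from finitely many band edges.

## I. Introduction

On certain lattices destructive interference produces energy bands without dispersion. The Lieb lattice [1] and its extensions [2] are among the simplest examples, and the former has been realized with photons and electrons [3]. Since a flat band has no kinetic energy scale, even weak disorder reorganizes its states completely.

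For flat bands that touch a dispersive band, Chalker, Pickles and Shukla [4] found critical states in the limit of vanishing disorder. Mao, Liu, Zhong and Römer [5] studied $\mathcal L(1),\dots,\mathcal L(4)$ by transfer matrices at $E=0$ and concluded that all states are localized for $W\ge1$; see also Ref. [6]. Weaker disorder was out of numerical reach. The standard rigorous criteria give complete localization only at large disorder [7,8].

For the square lattice with box disorder, a recent OpenAI preprint [9] presents a proof of pure point spectrum for all $W>0$. Its estimates also imply exponential decay, as noted in Ref. [10]. That theorem does not cover Lieb lattices. Eliminating their added sites produces random hoppings that are correlated with the site energies and, near a flat band, unbounded.

Here we prove complete localization on $\mathcal L(n)$ for all $n\ge1$ and $W>0$. The overall plan is due to Ref. [9]. It consists of absorbing ports closed by truncated Cauchy variables, a hierarchy of rare resonant cells, a limiting conductivity that vanishes by a capacity and submean argument, and a final bootstrap using shifts of the potential. Lemma 1 is a variant of the single-port comparison given there. We assume no result of that preprint. We construct resonant cells on $\mathcal L(n)$ and prove each step, in a form that does not require the box distribution.

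## II. Models and method

### A. The Lieb lattices $\mathcal L(n)$

The lattice has *hubs* at the points of $\mathbb Z^2$ and a *chain* of $n$ equally spaced sites between neighbouring hubs. We write $|x|$ for the maximum norm and $\Delta$ for the adjacency matrix. The Hamiltonian is $H=v-\Delta$.

The $v_x$ are independent, with a common bounded density $\rho$ that is continuous and positive on $(-h,h)$ and zero elsewhere. Here $h=W/2$. Constant $\rho$ gives the model of Ref. [5].

If $\Sigma_0$ is the clean spectrum, the spectrum of $H$ lies in $\Sigma_0+[-h,h]$. We fix
$$E\in\Sigma_0+(-h,h).$$
Constants $c,C>0$ may depend on $n,\rho,E$. We use four published results.

* **(F1)** For $0<s<1$, the average of $|(H-z)^{-1}_{xy}|^s$ over $v_x,v_y$ is bounded uniformly in $z$, the domain and the other potentials [7,11].
* **(F2)** For the one-dimensional Anderson model on $[-L,L]$ with box disorder of any positive width, the normalized eigenvectors obey $\mathbb E\sum_i|\phi_i(x)\phi_i(y)|\le Ce^{-c|x-y|}$ uniformly in $L$ [12].
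* **(F3)** If $\operatorname{Im}\mathsf K\le0$, the set of real $\theta$ with $\|M_1(\mathsf K+\theta)^{-1}M_2\|_{\rm HS}>t$ has measure at most $C\|M_1\|_{\rm HS}\|M_2\|_{\rm HS}/t$, with $C$ universal [13, Lemma 3.1].
* **(F4)** Exponential decay of a fractional moment of $(H-E-i\eta)^{-1}_{xy}$, uniform on an energy interval as $\eta\downarrow0$, implies exponential dynamical localization there, and pure point spectrum with exponentially decaying eigenfunctions [11, Ch. 7].

### B. Open systems and ports

An *open system* is a finite subgraph with bounded complex potentials $\zeta_x$ and absorptions $a_x=-\operatorname{Im}\zeta_x\ge0$. Put
$$G=(\zeta-\Delta-E)^{-1},\qquad S=1+2i\,a^{1/2}Ga^{1/2}.$$
All inverses below exist almost surely. Indeed, a null vector vanishes where $a>0$, so it would make $E$ an eigenvalue of a real matrix with absolutely continuous diagonal.

From $\operatorname{Im}G=G^*aG$, the symmetric matrix $S$ is unitary, and
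$$\operatorname{Im}G_{xx}=\sum_ya_y|G_{xy}|^2,\qquad \|a^{1/2}Ga^{1/2}\|\le1.\tag{1}$$
If $G^\circ$ is the resolvent with $x$ deleted, then
$$G=G^\circ+g\,uu^{T},\qquad g=G_{xx}=\frac1{\zeta_x-\Sigma}.\tag{2}$$
Here $u$ and $\Sigma$ do not depend on $\zeta_x$, and $\operatorname{Im}\Sigma=\sum_{y\ne x}a_y|u_y|^2$.

We say that $x$ *has density $D\ge1$* if $\operatorname{Re}\zeta_x$ is independent of the rest and has a density bounded by $D$. In that case
$$\mathbb E\operatorname{Im}G_{xx}\le\pi D,\qquad \mathbb P(|G_{xx}|>1/t)\le2Dt.\tag{3}$$

For a real scalar or vector function $f$, define
$$M_x=\sum_ya_y|G_{xy}|^2|f_x-f_y|^2,\qquad Q(f)=\tfrac12\sum_{x,y}|S_{xy}|^2|f_x-f_y|^2=2\sum_xa_xM_x.$$
Thus $Q(f)$ is the power dissipated at voltages $f$. We write $Q(f,f')$ for its bilinear form.

For $0<4\sigma\le b\le1$, define a law $\nu_{\sigma,b}$ by
$$\int\frac{\nu_{\sigma,b}(d\delta)}{\delta-z}=\frac{-1}{z+\sigma\mu(z)},\qquad \mu(z)=\frac{\sqrt{z^2-b^2}-z}{b}.$$
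Here $\mu$ maps the upper half-plane into the upper half of the unit disc, and $|\mu-i|\le2\min(1,|z|/b)$. Hence $|z+\sigma\mu|\ge|z+i\sigma|/2$. So $\nu_{\sigma,b}$ is a probability law on $[-b,b]$ with density at most $2\sigma/(\delta^2+\sigma^2)$.

A *port* at $x$ is a summand $-i\sigma$ of $\zeta_x$. To *close* it is to replace it by an independent $\delta\sim\nu_{\sigma,b}$.

**Lemma 1.** Closing a port increases $Q(f)$, on average over $\delta$, by at most
$$\mathrm{Err}_x=\frac{96\,\sigma M_x}{b\,(1+|G_{xx}|)}.$$

*Proof.* We may take $f$ scalar with $f_x=0$. Let $w=a^{1/2}u$ off $x$, and $m=\|fw\|^2$, so that $M_x=m|g|^2$. Inserting (2) in $Q=\operatorname{tr}(f^2-fSfS^*)$ gives
$$Q=\mathrm{const}-4\operatorname{Re}\big(ig\,w^TfS^{\circ*}fw\big)-4|g|^2(w^*fw)^2.$$
This is concave in $g$. Since $(w^*fw)^2\le m\operatorname{Im}\Sigma\le m/|g|$, its gradient is at most $12m$. If $\operatorname{Im}\Sigma=0$, it is constant.

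Otherwise put $z=\Sigma-\zeta_x-i\sigma$. Closing changes $g=-1/(z+i\sigma)$ to $g'=1/(\delta-z)$, and
$$|\mathbb Eg'-g|\le4\sigma|g|^2\min\Big(1,\frac1{b|g|}\Big)\le\frac{8\sigma|g|^2}{b(1+|g|)}.$$
Concavity gives the claim. ∎

### C. Local estimates

**Lemma 2.** Let $\Phi$ be a fixed matrix and $0<t<1$. Each of the following fails with probability at most $CDt$.

(a) If $y$ has density $D$, then $\|\Phi Ge_x\|\ge t^2|G_{xy}|\,\|\Phi Ge_y\|$.

(b) If $x,y$ are adjacent, and they and their neighbours have density $D$, then $\|\Phi Ge_x\|\ge t^9\|\Phi Ge_y\|$.

*Proof.* (a) Apply (2) at $y$ and project $\Phi Ge_x$ on $\Phi u$. This gives
$$|G_{yy}|\,\|\Phi Ge_x\|\ge|1+\alpha(\zeta_y-\Sigma)|\,|G_{xy}|\,\|\Phi Ge_y\|,$$
with $\alpha$ independent of $\zeta_y$. Suppose $t<1/2$ and $|1+\alpha(\zeta_y-\Sigma)|<t/(1+|\zeta_y-\Sigma|)$ for some allowed $\zeta_y$. Then $|\alpha|\ge c/(1+|\Sigma|)$, so this inequality holds on a set of measure at most $Ct$. Off that set,
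$$(1+|G_{yy}|)\|\Phi Ge_x\|\ge t|G_{xy}|\,\|\Phi Ge_y\|.$$
Now use (3) and rescale $t$.

(b) Write $G_{xy}=P_1/P_2$, a cofactor over the determinant. Both are multi-affine in the at most six potentials in question. Set all these to $E-iT$, with $T$ a large constant. The entries of $G$ among these sites are then at most $1/T$, and the equations at $x$ and $y$ give $|G_{xy}|=T^{-2}(1+O(1/T))$.

By the finite-rank determinant formula, $|P_2|$ at any allowed point is at most $C$ times its value at this complex point. Hence $|G_{xy}|\ge c|P_1|/\|P_1\|$, where $\|P_1\|$ is the largest modulus of a coefficient.

Since $\mathbb P(|\alpha+\beta v|<t\max(|\alpha|,|\beta|))\le CDt$, induction on the variables gives $\mathbb P(|P_1|<t^6\|P_1\|)\le CDt$. Combine this with (a). ∎

For a finite set $Z$ of hubs, let $\Omega^\circ$ consist of $Z$ and all chains attached to it. Let $B$ be the set of the other end hubs of these chains. We call $\Omega=\Omega^\circ\cup B$ a *patch*. Its *rim* $\Gamma$ consists of the chains from $Z$ to $B$ together with both their end hubs.

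Let $G^e$ be the resolvent with $\Omega^\circ$ deleted and $\zeta=E-i$ on $B$. For diagonal $\Phi$ supported outside $\Omega$, put
$$\mathcal E=\|\Phi G^e1_B\|_{\rm HS}^2.$$
This does not depend on the potentials in $\Omega$.

**Lemma 3.** For $x\in\Omega^\circ$,
$$\|\Phi Ge_x\|^2\le C\mathcal E\sum_{y\in\Gamma}|G_{xy}|^2,\qquad \mathcal E\le C\sum_{y\in\Gamma\setminus B}\|\Phi Ge_y\|^2.\tag{4}$$
Now take $x'\in\Omega^\circ$ and $\Phi_y=a_y^{1/2}|f_y-f_{x'}|$ outside $\Omega$, so that $\|\Phi Ge_{x'}\|^2\le M_{x'}$. If $x$ carries a port and the rim sites have densities $D_y$, then averaging over them gives
$$\mathbb E\,\mathrm{Err}_x\le Cb^{-1}\sqrt\sigma\,\Big(\mathcal E\sum_{y\in\Gamma}D_y+(\operatorname{osc}_\Omega f)^2\Big).\tag{5}$$

*Proof.* Outside $\Omega^\circ$, the vector $Ge_x$ is $G^e$ applied to a source on $B$ of norm at most $C\|1_\Gamma Ge_x\|$. This proves the first bound.

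For $j\notin\Omega$, the same argument and $\|1_BG^e1_B\|\le1$ give $\|1_BG^ee_j\|\le C\|1_\Gamma Ge_j\|$. A chain site has only two neighbours, so the equation at the last site of each chain expresses $Ge_j$ on $B$ through its values on $\Gamma\setminus B$. Summing over $j$ with weights $\Phi_j^2$ proves the second bound.

For (5), use $M_x\le2\|\Phi Ge_x\|^2+2(\operatorname{osc}_\Omega f)^2\operatorname{Im}G_{xx}$. Let $G'$ have one more unit of absorption at $x$. Then $|G_{xy}|/(1+|G_{xx}|)\le|G'_{xy}|$. By (1) and (3), $\mathbb E|G_{xy}|^2\le\pi D_y/\sigma$ and $\mathbb E|G'_{xy}|^2\le\pi D_y$. Apply (4) and Cauchy–Schwarz. ∎

### D. Resonant cells

The *cell* $\mathcal C_L$ consists of the hubs with $|x|\le L$ and all attached chains. For large $L$, the Appendix constructs a real potential $v^0$ on $\mathcal C_L$, with values in a fixed compact subset of $(-h,h)$, whose resolvent $G^0$ satisfies
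$$\max_x\sum_y|G^0_{xy}|e^{c|x-y|}\le L^C,\qquad |\gamma|\ge cL,\qquad |\psi_x|\le L^C|\psi_y|\quad(x,y\text{ adjacent}).\tag{6}$$
Here $\gamma=G^0_{00}$ and $\psi=G^0e_0/\gamma$. Put $v^*=v^0_0-1/\gamma$.

**Lemma 4.** For large $L$ there are $\sigma\in[e^{-CL},e^{-cL}]$, a patch $\Omega_L\subset\mathcal C_L$ with $0\in\Omega_L^\circ$, and intervals $I_x$ centred at $v^0_x$, with the following properties. The intervals have lengths between $e^{-CL}$ and $1/L$, and at least $L^{-C}$ on the rim of $\Omega_L$.

Suppose an open system contains the cell, with $\zeta_0=v^*-i\sigma$ and the other $\zeta_x$ independent and uniform on $I_x$. Then, for any fixed $\Phi$ and exterior of $\Omega$:

(a) If $\Omega=\Omega_L$, then $\mathcal E\le e^{C\log^3L}\,\mathbb E\,\sigma\|\Phi Ge_0\|^2$.

(b) If $\Omega$ is the patch of a square of side $L'$ containing the cell, and its other sites have density $C$, then $\mathcal E\le e^{CL'^2}\,\mathbb E\,\sigma\|\Phi Ge_0\|^2$.

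*Proof.* Let $\epsilon=e^{-c_1L}$, with $c_1$ so small that $U=\{x:|\psi_x|\ge\epsilon\}$ lies in $|x|\le L/2$. Define $\Omega_L$ by the hubs within graph distance $\log^2L$ of $U$. For a large constant $p$, give $I_x$ the half-width $L^{-p}\min(1,\epsilon^2/\psi_x^2)$, and put $\sigma=L^{2p+8}\epsilon^2$.

Let $G^1$ be the resolvent of the isolated cell with the sampled potentials, but with $v_0^0$ at the origin. Put $\gamma'=G^1_{00}$. By a Neumann series, $G^1$ obeys the first bound in (6) up to a factor 2. The resolvent identity then gives
$$|G^1_{x0}/\gamma-\psi_x|\le\epsilon/2,\qquad |\gamma'-\gamma|\le\gamma^2\epsilon^2.$$

In the full system, $\Psi=Ge_0$ satisfies on $\Omega_L^\circ$
$$\Psi=\lambda G^1e_0+G^1\beta,\qquad \lambda=1+(\gamma^{-1}+i\sigma)\Psi_0.$$
The source $\beta$ lives on the rim $\Gamma$ of $\Omega_L$, and $\|\beta\|_1\le C\sum_\Gamma|\Psi_y|$. By (1) and (3), $\|\beta\|_1\le L^{p+3}/\sqrt\sigma$ with probability at least $0.9$. Evaluating at the origin gives
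$$\lambda\,(1-\gamma'/\gamma-i\sigma\gamma')=1+(\gamma^{-1}+i\sigma)(G^1\beta)_0.$$
Since $|\psi|<\epsilon$ on the rim, the right side has modulus at least $1/2$. The bracket on the left has modulus at most $3\sigma|\gamma|$. So $|\lambda\gamma|\ge1/(6\sigma)$.

On $U$ we have $|G^1\beta|\le L^Ce^{-c\log^2L}/\sqrt\sigma$. Therefore
$$\sqrt\sigma\,|G_{0x}|\ge L^{-C}\qquad(x\in U).\tag{7}$$

Join each $y\in\Gamma\setminus B$ of the patch $\Omega$ to $U$ by a path in $\Omega^\circ$, stopped at its first point $x\in U$. Its length is $O(\log^2L)$ in case (a) and $O(L')$ in case (b). By the last bound in (6), its sites and their neighbours have density $L^C$.

Apply Lemma 2(b) along every path and Lemma 2(a) to the pairs $(0,x)$. Take $t$ to be a large negative power of $L$, respectively $L'$. With probability at least $1/2$, all these bounds and (7) hold. The second inequality in (4) finishes the proof. ∎

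### E. A hierarchy of ports

Fix a small $\varepsilon_0>0$ and a Lipschitz probability density $\rho_0$, compactly supported in $(-h,h)$, with $(1-\varepsilon_0)\rho_0\le(1-\varepsilon_0/2)\rho$.

For $k\ge k_0$, put $L_k=2^k$ and $\eta_k=e^{-L_k^5}$. The half-open d yadic squares of side $4L_k$ are the *$k$-blocks*. At the centre of each we place a copy of $\mathcal C_{L_k}$, called a *$k$-cell*, with the strength $\sigma_k$ of Lemma 4. Each site independently receives one label.

* With probability $1-\varepsilon_0$ it is *good*. Its potential is a sample of $\rho_0$ plus $\sum_k\delta_{x,k}$, with independent $\delta_{x,k}\sim\nu_{\eta_k,1/L_k}$.
* If it lies in a $k$-cell, it has label $k$ with probability $e^{-L_k^2}$. Its potential is then uniform on $I_x$, or equals $v^*+\delta$ with $\delta\sim\nu_{\sigma_k,1/L_k}$ at the centre.
* Otherwise its potential has the law that makes the total density equal to $\rho$.

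The last law exists for large $k_0$. The good density is then uniformly close to $\rho_0$, and the labels $k$ contribute at most $\sum_ke^{-L_k^2+CL_k}$ on a compact subset of $(-h,h)$. The labels therefore leave the law of $H$ unchanged.

A $k$-cell is *complete* if all its sites have label $k$. This has probability $p_k\in[e^{-CL_k^4},e^{-L_k^4}]$.

We work in $[-N,N]^2$ with $N=4L_J$, assigning boundary sites to the adjoining block. A *stage* is an integer function $s$ with $k_0\le s\le m\le J$ that is constant on $m$-blocks. The system at stage $s$ is defined by two replacements:

* At good sites, $\delta_{x,k}$ becomes the port $-i\eta_k$ for every $k\ge s(x)$.
* At centres of complete $k$-cells with $s(x)\le k\le J$, $\delta$ becomes the port $-i\sigma_k$.

We also allow *probes*. These are additional prescribed absorptions $\tau_x\in[0,1]$, present only if $x$ is good. We write $Q_s$ for the resulting form, and $\|\nabla f\|^2$ for the sum of $|f_x-f_y|^2$ over bonds.

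Three consequences of this construction will be needed.

*Cutoffs.* The *ring* of radius $R$ is $\{R\le|x|\le2R\}$ or a translate. Call a bond good if both its ends are good. A self-avoiding path of $\ell$ bonds, fewer than half of them good, contains at least $\ell/4$ sites that are not good.

For small $\varepsilon_0$, a union bound shows that, except with probability $Ce^{-cR}$, every crossing of the ring uses at least $R/4$ good bonds in its interior. Truncating the distance that counts only good bonds gives a *cutoff* $\chi$. It equals 1 inside the ring and 0 outside. It varies only across good bonds in the interior of the ring, by at most $4/R$ per bond.

*Screening.* Suppose $s\le k$ on the ring. Conjugating $G^{-1}$ by $e^{c\eta_kR\chi}$, as in Ref. [14], changes its form by at most $a/2$. The norm bound in (1) survives up to a factor 2. Hence
$$\mathbb E|S_{xy}|^2\le Ce^{-c\eta_kR}\quad\text{if the ring separates }x\text{ from }y.\tag{8}$$

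*Shifts.* Adding small numbers $t_x$ to the potentials of good sites changes each marginal density by a factor $1+O(t_x)$ of mean one. So the joint density of the potentials changes by a factor $\varrho$ with
$$\mathbb E\varrho^2,\ \mathbb E\varrho^{-1}\le\exp\Big(C\sum_xt_x^2\Big).\tag{9}$$

## III. Results

Let $\mathcal N$ be the finite set of endpoints of the components of $\Sigma_0+(-h,h)$.

**Theorem.** Let $n\ge1$ and $W>0$. Almost surely, $H$ on $\mathcal L(n)$ has an orthonormal basis of exponentially decaying eigenfunctions. Moreover, for every compact interval $I$ disjoint from $\mathcal N$ there are $C,\xi<\infty$ such that
$$\mathbb E\big|(H-E-i\eta)^{-1}_{xy}\big|^{1/8}\le Ce^{-|x-y|/\xi}\tag{10}$$
for $E\in I$ and all small $\eta>0$, and
$$\mathbb E\sup_t\big|\big(e^{-itH}1_I(H)\big)_{xy}\big|\le Ce^{-|x-y|/\xi}.$$
The bound (10) also holds on periodic strips of every sufficiently large width $M$, with constants independent of $M$.

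All flat-band energies, and indeed all of $\Sigma_0$, lie outside $\mathcal N$.

### A. Closing the hierarchy

**Proposition 5.** There are $C_0$ and $\varepsilon_k\to0$, independent of $N$, $m$ and the probes, such that every deterministic $f$ satisfies
$$\mathbb EQ_s(f)\le C_0\|\nabla f\|^2.\tag{11}$$
Let $k\le s\le s'$. Suppose $\tilde f$ depends only on the labels and the stage-$s$ potentials, and $|\tilde f_x-\tilde f_y|\le|f_x-f_y|$ for all $x,y$. Then
$$\mathbb EQ_{s'}(\tilde f)\le\mathbb EQ_s(\tilde f)+\varepsilon_k\|\nabla f\|^2.\tag{12}$$

*Proof.* Consider raising the stage from $k$ to $k+1$ on some $m$-blocks. We close first the cell ports and then the good-site ports of index $k$. In either batch, leave each port open independently with probability $t$, and lower $t$ from 1 to 0.

By Lemma 1, both $-\partial_t\mathbb EQ(f)$ and $-\partial_t\mathbb EQ(\tilde f)$ are at most
$$\mathcal R=\mathbb E\sum_x\mathrm{Err}_x.$$
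The sum is over the batch, and $\mathrm{Err}_x$ is computed for $f$ with the port at $x$ held open. We bound $\mathcal R$ in two ways.

*First bound.* Let $\Omega_j$ be the patch of the closed $j$-block containing $x$, and let $x'$ be the centre of its $(k+1)$-block. Let $j\ge k+1$ be minimal such that no complete cell of level in $(j,J]$ meets $\Omega_j$. If $j>k+1$, minimality forces the $j$-cell at the centre of $\Omega_j$ to be complete.

On the event that a given $j$ occurs, the system agrees with the one in which all higher-level cells meeting $\Omega_j$ are treated as incomplete. Let $\mathcal E_j$ be the quantity $\mathcal E$ for this modified system, with $\Phi$ centred at $x'$. Cells of level at most $j$ avoid the rim. So $\mathcal E_j$ is independent of all labels and potentials in $\Omega_j$.

The average of $D_y$ over the label at $y$ is bounded. By (5), this $j$ contributes to $\mathbb E\,\mathrm{Err}_x$ at most
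$$CL_k\sqrt\sigma\,p'_j\,\big(L_j\,\mathbb E\mathcal E_j+(\operatorname{osc}_{\Omega_j}f)^2\big),$$
where $p'_{k+1}=1$ and $p'_j=p_j$ otherwise.

Now consider the event that the cell at $x'$ is complete and all other sites of $\Omega_j$ are good. It has probability at least $p_{k+1}e^{-CL_j^2}$. On it, the modified system is again the actual one, and the port at $x'$ is open. Lemma 4(b) gives
$$\mathbb E\mathcal E_j\le p_{k+1}^{-1}e^{CL_j^2}\,\mathbb E\,a_{x'}M_{x'}.$$
Sum over $j$ and $x$, using $p_j\le e^{-L_j^4}$ and $\sum_x(\operatorname{osc}_{\Omega_j}f)^2\le CL_j^4\|\nabla f\|^2$. We obtain
$$\mathcal R\le\sqrt\sigma\,e^{CL_k^4}\big(\mathbb EQ(f)+\|\nabla f\|^2\big).$$
For good-site ports, $\sigma=\eta_k$, and this factor is at most $Ce^{-L_k}$.

*Second bound.* For a cell port, condition on all labels. Apply (5) and Lemma 4(a) in the port's own patch, with $x'=x$. Since the port is open with probability $t$,
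$$\mathcal R\le Ct^{-1}e^{-cL_k}\big(\mathbb EQ(f)+\|\nabla f\|^2\big).$$
The smaller of the two factors has integral over $t$ at most $CL_k^4e^{-cL_k}$, which is summable in $k$.

At stage $k_0$, (8) gives $\mathbb EQ_{k_0}(f)\le C\|\nabla f\|^2$. Gronwall's inequality yields (11). Summing the errors from level $k$ onwards yields (12). ∎

### B. The limiting conductivity

Let $X$ be either coordinate function, and put
$$q_x=\tfrac12\sum_{|y-x|<r}|S_{xy}|^2(X_x-X_y)^2.$$

**Lemma 6.** For each $k$ there is $d_k\ge0$ with the following property. Suppose that on a square of side $4r$ the stage is $k$ and the probes are at most $\tau$. Then the sum of $q_x$ over the concentric square of side $2r$, divided by its area, tends to $d_k$ in $L^1$ as $r\to\infty$ and $\tau\to0$. The convergence is uniform in the stage and probes elsewhere. Without probes, $\mathbb EQ_k(X)/(2N)^2\to d_k$ as $N\to\infty$.

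*Proof.* By (8), the terms with large $|x-y|$ are uniformly small in $L^1$.

Let $G'$ belong to the system restricted to distance $2\ell$ from $x$, without probes. Let $\chi$ be a cutoff of radius $\ell$ about $x$. Then
$$G\chi-\chi G'=-G\big([H,\chi]-i(a-a')\chi\big)G'.$$
By (1), this gives $|S_{xy}-S'_{xy}|\le C(\ell^{-1}+\tau)/\eta_k$ for $|x-y|<\ell$.

Ignoring cells of level above $j$ changes $S'$ with a probability that tends to zero as $j\to\infty$. Thus $q_x$ is a uniform $L^1$ limit of bounded fields with periodic law and finite range of dependence. The law of large numbers for these fields proves the first claim. The second follows using (8). ∎

By (12), $d_m\le d_k+C\varepsilon_k$ for $m\ge k$. Hence $d=\lim_kd_k$ exists.

**Proposition 7.** For both coordinate directions, $d=0$.

*Proof.* Suppose $d>0$. We choose large numbers in the order $K,A,\Theta,k,m,N$, with $K$ a power of two. Unless indicated, $c$ and $C$ do not depend on them.

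Put $r=L_m^6$ and $R=K^2r$. Tile the domain by squares of side $8R$. In each, call the central square of side $2r$ the *core*. Call the rest of the central square of side $2R$ the *annulus*. Let $s=m$ on the annuli and $s=k$ elsewhere.

*Step 1: $X$ is almost harmonic.* For the $i$th core, choose a $C$-Lipschitz function $\varphi_i$ supported within distance $2r$ of its centre. On the core, let it equal $X$ minus its central value. For $0<t\le1$ put
$$\tilde f=X-t\sum_i\varphi_i\operatorname{sign}Q_s(X,\varphi_i).$$
Apply (12) from $s$ to $m$ and from $k$ to $s$, with $f$ a multiple of the position vector. Together with (11), this gives
$$\mathbb EQ_m(\tilde f)\le\mathbb EQ_k(X)-2t\sum_i\mathbb E|Q_s(X,\varphi_i)|+C(t^2+\varepsilon_k)N^2.$$
We have $\sum_{y\ne x}|S_{xy}|^2\le\min(1,4a_x\operatorname{Im}G_{xx})$. Hence, as $m\to\infty$,
$$N^{-2}\,\mathbb EQ_m(\tilde f-X)\le Cr^2\Big(\eta_m+\sum_{j\ge m}p_j\Big)\to0.$$
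Use $d_k,d_m\to d$ and optimize $t$. For large $m$ and then large $N$, some core satisfies
$$\mathbb E|Q_s(X,\varphi)|\le\varepsilon'_kR^2,\qquad \varepsilon'_k\to0.\tag{13}$$

Take its centre as the origin. Let $Y$ be $C$-Lipschitz, equal to $X$ for $|x|\le2R$, and zero for $|x|\ge4R$. Replacing $X$ by $Y$ in (13) affects only pairs separated by the ring of radius $R$. For these, (8) gives
$$\mathbb E|S_{xy}|^2\le C\min\big(e^{-c\eta_kR},e^{-c\eta_m|x-y|}\big).$$
Since $R\gg\log(1/\eta_m)$, the total change tends to zero as $m\to\infty$.

*Step 2: closing the annulus.* We now restore the true potentials in this annulus, and treat all cells meeting it as incomplete. We claim that, with or without probes, this changes $S$ by at most $r^{-10}$ in Hilbert–Schmidt norm, with probability tending to one.

Indeed, with such probability no complete cell of level at least $m$ meets the annulus, and $|\delta_{x,j}|\le\sqrt{\eta_j}$ there for all $j\ge m$. Only good sites then change, each by $O(\sqrt{\eta_m})$. The resolvent identity, (1) and (3) bound the change of $S$ in probability by $R^C\eta_m^{1/2}$.

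From now on we use the closed annulus. Let $b$ equal $1/(Kr)$ on the good sites of the ring of radius $Kr$, and zero elsewhere. Add $\theta b$ to the potential. Let $S(\theta)$ be the block of $S$ on the sites outside the annulus, and set
$$F(\theta)=\operatorname{tr}\big(\varphi\,S(\theta)^{-1}[S(\theta),Y]\big).$$
For real $\theta$, $S(\theta)$ is unitary and $F=Q(Y,\varphi)$. In the lower half-plane, $S(\theta)$ is analytic and contractive. So $F\det S$ is bounded and analytic there.

*Step 3: $F(-iA)$ is large.* The value $\theta=-iA$ corresponds to probes $Ab$. Write $S_0=S(-iA)$ and $\kappa=\operatorname{tr}(1-S_0^*S_0)$.

By unitarity of the full matrix $S$, we have $\kappa\le Q(f)$ whenever $f=1$ on the ring and $f=0$ outside the annulus. In two dimensions a logarithmic profile achieves $\|\nabla f\|^2\le C/\log K$.

By (11), Lemma 6 and Step 2, the following hold with probability at least $1/2$ once $K$, $k$ and $m$ are large. The ring has a cutoff $\chi$, and
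$$\kappa\le\min(\tfrac12,\tfrac d{32}),\qquad \|[Y,S_0]\|^2_{\rm HS}\le CR^2,\qquad dr^2\le\|[\varphi,S_0]\|_{\rm HS}^2\le Cr^2.$$
We work on this event. It implies $|\det S_0|\ge1/2$, and $S_0^{-1}-S_0^*$ has trace norm at most $2\kappa$.

The identity $[\chi,G]=G[H,\chi]G$ bounds the block of $S_0$ between the core and the outer region by $C\kappa/A$ in Hilbert–Schmidt norm. Split $Y=\varphi+(Y-\varphi)$, where the second part vanishes on the core. Then, for large $A$,
$$|F(-iA)|\ge\tfrac12\|[\varphi,S_0]\|_{\rm HS}^2-4\kappa r^2-CrR/A\ge dr^2/4.$$

*Step 4: the contradiction.* Let $\varpi$ be the Poisson measure of $-iA$ on the real line. Since $S_0=\int S\,d\varpi$, unitarity gives $\int\|S-S_0\|_{\rm HS}^2\,d\varpi=\kappa$. Therefore
$$\int|F|\,d\varpi\le\tfrac12\int\|[Y,S]\|_{\rm HS}\|[\varphi,S]\|_{\rm HS}\,d\varpi\le CRr.$$
The submean inequality for $|F\det S|^{1/2}$ gives $\int|F|^{1/2}d\varpi\ge(dr^2/8)^{1/2}$. By Cauchy–Schwarz, $\varpi\{|F|>dr^2/32\}\ge cd/K^2$.

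Take expectations, and choose $\Theta$ so that $\varpi\{|\theta|>\Theta\}$ is sufficiently small. Then some $|\theta|\le\Theta$ satisfies
$$\mathbb P\big(|F(\theta)|>dr^2/32\big)\ge c'd/K^2.$$
But $F$ depends on the ring only through its potentials. By (9) and (13), this probability is at most
$$e^{C\Theta^2}\big(CK^4\varepsilon'_k/d+o(1)\big)^{1/2}.$$
Taking $k$ and then $m$ large gives a contradiction. ∎

### C. Exponential localization

We now prove the Theorem in three steps.

*Step 1: transmission across an annulus is small.* Fix a large constant $A$. Let $b_R=A/R$ on the good sites of the ring of radius $R$, and zero elsewhere. Let $G$ be the resolvent of $H-ib_R-ib_{4R}$ restricted to $\mathcal D_R=\{R\le|x|\le8R\}$, and put
$$T_R=b_{4R}^{1/2}Gb_R^{1/2}.$$

Let $\tilde G$ and $\tilde T$ be the same objects in any larger open system that agrees with this one on $\mathcal D_R$. If both rings have cutoffs $\chi_R,\chi_{4R}$, then
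$$\|\tilde T\|_{\rm HS}\le2\|T_R\|_{\rm HS},\qquad \|T_R\|_{\rm HS}\le2\|\tilde T\|_{\rm HS}.\tag{14}$$
To see this, write $[H,\chi_R]=b_R^{1/2}\Xi\,b_R^{1/2}$ with $\|\Xi\|\le C/A$. By (1), the identity $[\chi_R,\tilde G]=\tilde G[H,\chi_R]\tilde G$ gives
$$\|\tilde T\chi_R\|_{\rm HS}\le(C/A)\|\tilde T\|_{\rm HS}.$$
For $\chi=\chi_{4R}-\chi_R$, the identity $\tilde G\chi-\chi G=-\tilde G[H,\chi]G$ gives
$$\|\tilde T(1-\chi_R)\|_{\rm HS}\le\|T_R\|_{\rm HS}+(C/A)\big(\|T_R\|_{\rm HS}+\|\tilde T\|_{\rm HS}\big).$$
Adding these proves the first bound for large $A$. Exchanging the two systems proves the second.

Take $f=1$ for $|x|\le2R$ and $f=0$ for $|x|\ge4R$, with Lipschitz constant $C/R$. At stage $m$ with probes $b_R+b_{4R}$, we have $\|\tilde T\|_{\rm HS}^2\le Q_m(f)$. Apply (12) and (14), and let $m,N\to\infty$ using Fatou's lemma. Lemma 6 and (8) then give, for every $k$,
$$\limsup_{R\to\infty}\mathbb E\|T_R\|_{\rm HS}^2\le C\big(d_k^{(1)}+d_k^{(2)}+\varepsilon_k\big).$$
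The superscripts denote the two directions. Missing cutoffs contribute at most $CR^2e^{-cR}$. By Proposition 7,
$$\mathbb E\|T_R\|_{\rm HS}^2\to0.\tag{15}$$

*Step 2: decay faster than any power.* Fix $x$ in the unit cell at the origin. Let $R_j=4^j\sqrt L$ for $0\le j\le\ell$, where $\ell$ is maximal with $R_\ell\le L/4$. Write $b_j=b_{R_j}$. All these rings have cutoffs $\chi_j$, except with probability $Ce^{-c\sqrt L}$.

On $|y|\le2R_j$, define
$$w_j=\Big(H+\sum_{l<j}\theta_lb_l-E-ib_j\Big)^{-1}e_x,\qquad g_j=\|b_j^{1/2}w_j\|.$$
Let $\mathcal G$ be the resolvent defining $w_{j+1}$. Applying $\mathcal G^{-1}$ to $\chi_jw_j$ shows that
$$w_{j+1}=\chi_jw_j-\mathcal G\,b_j^{1/2}\big(\Xi+(\theta_j+i)\chi_j\big)b_j^{1/2}w_j.$$
On the support of $b_j$, the Schur formula gives $b_j^{1/2}\mathcal Gb_j^{1/2}=(\mathsf K+\theta_j)^{-1}$ with $\operatorname{Im}\mathsf K\le0$. Comparison with $\theta_j=-i$ gives
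$$b_{j+1}^{1/2}\mathcal Gb_j^{1/2}=\tilde T\big[1-(\theta_j+i)(\mathsf K+\theta_j)^{-1}\big].$$
Here $\tilde T$ obeys (14), and $\tilde T,\mathsf K,w_j$ do not depend on $\theta_j$. By (F3),
$$\tfrac12\int_{-1}^1g_{j+1}^{1/2}\,d\theta_j\le C\|T_{R_j}\|_{\rm HS}^{1/2}\,g_j^{1/2}.$$

Integrate successively over $\theta_{\ell-1},\dots,\theta_0$. The $T_{R_j}$ with indices of equal parity are independent. Also $\mathbb Eg_j^2\le C$ by (1) and (3). Hölder's inequality and (15) give
$$\mathbb E_\theta\mathbb E\,g_\ell^{1/2}\le C\,o(1)^\ell+Ce^{-c\sqrt L}\qquad(L\to\infty).$$

The variable $g_\ell$ depends on the shifted rings only through their potentials. So (9) gives
$$\mathbb E\,g_\ell^{1/4}\big|_{\theta=0}\le C^\ell\big(\mathbb E_\theta\mathbb E\,g_\ell^{1/2}\big)^{1/2}.$$
Since $\ell\asymp\log L$, this decays faster than any power of $L$.

Let $G^L$ be the resolvent of the true Hamiltonian on $|y|\le L$. Applying its inverse to $\chi_\ell w_\ell$ at $\theta=0$ gives $|G^L_{ux}|\le Cg_\ell\sum_y|G^L_{uy}|$ for boundary sites $u$. By (F1) and Cauchy–Schwarz,
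$$\max_u\mathbb E|G^L_{xu}|^{1/8}=O(L^{-q})\quad\text{for every }q.\tag{16}$$

*Step 3: iteration.* We use a finite-volume argument of the type in Ref. [15]. Let $G=(H-z)^{-1}$ on the whole lattice, with $\operatorname{Im}z>0$. For distant $y$,
$$G_{xy}=\sum G^L_{xu}\,G_{u'y},$$
summed over the bonds $(u,u')$ leaving the box.

The proof of (4) applies unchanged at $z$. Use it with $\Phi$ the projection on $y$ and the patch of the hubs within distance $L+3$ of the origin. Then $G^L$ and $\mathcal E$ are independent. Neither depends on the potentials at $u'$ or on the rim. Averaging those potentials by (F1), and then using the second bound in (4), gives
$$\mathbb E|G_{xy}|^{1/8}\le CL^3\,\max_u\mathbb E|G^L_{xu}|^{1/8}\,\max_{w\in\Gamma}\mathbb E|G_{wy}|^{1/8}.$$

By (16), we can fix $L$ so that the coefficient of the last maximum is below $1/2$ at $z=E$. It remains so for $z$ near $E$, because (F1) gives uniform integrability. Translation invariance and iteration yield (10) near $E$. The same iteration works on every periodic strip wide enough to contain the patch.

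Outside $\Sigma_0+[-h,h]$, (10) is the Combes–Thomas bound [14]. Compactness now gives (10) on $I$, and (F4) gives the spectral and dynamical statements off $\mathcal N$. By (3), the finite set $\mathcal N$ almost surely carries no spectral weight. ∎

## IV. Conclusions

All eigenstates of $\mathcal L(n)$ are exponentially localized at every positive disorder strength. This removes the restrictions $W\ge1$ and $n\le4$ of Ref. [5] and replaces numerical evidence by a proof. For $E\notin\mathcal N$, the decay length of the Green function on periodic strips stays bounded as $M\to\infty$, so the reduced localization length is $O(1/M)$. Critical behaviour of the kind found in Ref. [4] can therefore persist on these lattices only over a finite distance when $W>0$.

The argument gives no useful estimate of $\xi$ as $W\to0$. Whether the flat-band fit $\xi\propto W^{-2}$ of Ref. [5] is asymptotically correct remains open.

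## Appendix: Dispersion relation and the cell potential

Give all chain sites the potential $\bar v$, and write $e=E-\bar v=-2\cos q$, with $q$ possibly complex. Away from the flat-band values $q=j\pi/(n+1)$, $1\le j\le n$, eliminating the chains leaves the hub operator
$$v-\bar v-t\big(\Delta_\square+\Pi(e)\big).$$
Here $\Delta_\square$ is the adjacency matrix of $\mathbb Z^2$, and
$$t=\frac{\sin q}{\sin(n+1)q},\qquad \Pi(e)=2\cot q\,\sin(n+1)q-4\cos(n+1)q.$$
The function $\Pi$ is a polynomial in $e$. Such an $e$ lies in $\Sigma_0$ exactly when $|\Pi(e)|\le4$. It cannot be isolated in $\Sigma_0$, since $\Delta_\square$ has no eigenvalues.

At a flat-band value, $|\Pi|=4$. The derivative is nonzero there unless $q=\pi/2$, in which case
$$|\Pi|=4-2n(n+1)(q-\pi/2)^2+\dots$$
Thus $\Sigma_0$ is the closure of $\{|\Pi|<4\}$. We may therefore fix $\bar v\in(-h,h)$ with $|\Pi(e)|<4$.

We next open a gap with a separable potential, in the spirit of Ref. [16]. In $\mathcal C_L$ take the hub potentials
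$$\bar v+t(\omega_{x_1}+\omega_{x_2}-\lambda),\qquad |\omega_i|\le\delta'\ll\delta,\quad|\lambda|<\delta,$$
with $\delta$ fixed and small. The hub operator is $t(\mathsf J-\lambda)$, where
$$\mathsf J=\mathsf j\otimes1+1\otimes\mathsf j-\Pi(e)$$
and $\mathsf j$ is the one-dimensional Hamiltonian with potential $\omega$.

By (F2) and Markov's inequality, we can choose $\omega$ so that $\sum_i|\phi_i(x)\phi_i(y)|\le CL^2e^{-c|x-y|}$ for all $x,y$. Expanding in product eigenvectors gives
$$|(\mathsf J-\lambda)^{-1}_{xy}|\le\frac{CL^4e^{-c|x-y|}}{\operatorname{dist}(\lambda,\operatorname{spec}\mathsf J)}.$$

For large $L$, the spectral measure of $\mathsf J$ at the origin gives mass at least $c$ to $(-\delta/2,\delta/2)$. This holds for $\omega=0$ because $|\Pi(e)|<4$, and persists for small $\delta'$ by norm continuity. Hence some eigenvalue $\lambda_0$ in that interval has weight at least $cL^{-2}$.

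The interval $(\lambda_0,\lambda_0+L^{-5})$ contains an eigenvalue-free interval of length $cL^{-7}$. There the derivative of $(\mathsf J-\lambda)^{-1}_{00}$ is at least $cL^8$. Some $\lambda$ in its middle third therefore has $|(\mathsf J-\lambda)^{-1}_{00}|\ge cL$. Restoring the chains only introduces bounded local factors and terms. This proves the first two bounds in (6).

Finally, perturb all potentials independently and uniformly by at most $L^{-C'}$. For large $C'$, those two bounds persist by a Neumann series. Apply Lemma 2(b) with $\Phi=e_0^T$ and take a union bound over bonds. With positive probability the third bound in (6) holds as well. Any such realization serves as $v^0$.
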